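\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Ade}{\mathbf{A}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
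\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Eisenstein cohomology and non-vanishing]{Ordinary Eisenstein cohomology and non-vanishing of Rankin-Selberg convolutions on $\GL_n\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be even and let $\Pi$ be a cohomological cuspidal representation of $\GL_n$ over $\QQ$, which is ordinary at $p$ and has a sufficiently wide gap in the middle of its weight. We prove that $L(\frac12,\Pi\times f)\neq0$ for $100\%$ of the newforms $f$ of weight $k$ on $\Gamma_1(Np^m)$ as $m\to\infty$, with a power saving in the number of exceptions. For every fixed nebentypus outside a finite set, the number of exceptions is at most of the order of the square root of the size of the family. There is no bound on $n$, and $\Pi$ need not be self-dual.
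\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Since the conjecture of Birch and Swinnerton-Dyer it has been a basic problem to decide how often the $L$-functions in a family vanish at the center of the critical strip. One expects that, as long as the functional equation does not force a zero, this happens only on a set of density zero \cite{KS}. The usual approach is the method of moments. It gives a positive proportion of non-zero values if the conductors are small enough in terms of the size of the family, and it breaks down when the degree of the $L$-functions becomes large.

In this paper we treat the values $L(\frac12,\Pi\times f)$, where $\Pi$ is a fixed cuspidal representation of $\GL_n$ over $\QQ$ and $f$ varies over modular forms. For $n=2$ Kowalski, Michel and VanderKam \cite{KMV} obtained a positive proportion of non-zero values in the level aspect. For $n=3$ Li \cite{Li}, and for $n=4$ Blomer, Li and Miller \cite{BLM}, found infinitely many Maass forms $f$ with a non-zero value when $\Pi$ is self-dual of level one. The introduction of \cite{BLM} describes the barrier that analytic methods meet at $n=4$. For $n=1$, congruences modulo $2$ have recently given density one for quadratic twists of forms of level one \cite{Jin,Xue}. We know of no earlier result that gives density one for a cuspidal $\Pi$ with $n\geq2$, or a positive proportion for $n\geq4$. We prove the expected density one statement for every even $n$, under hypotheses on $\Pi$ at $\infty$ and at $p$, for levels that grow at $p$.

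Here is the precise setting. Fix a prime $p$, an integer $N$ prime to $p$, a weight $k\geq2$, and a unitary cuspidal representation $\Pi$ of $\GL_n(\Ade)$ with $n=2a$. Write $D_\ell$ for the discrete series of $\GL_2(\RR)$ of lowest weight $\ell+1$ with trivial action of the positive scalars. We assume:
\begin{itemize}
\item[(A)] $\Pi_\infty$ is induced from $D_{\ell_1}\otimes\cdots\otimes D_{\ell_a}$, where $\ell_1>\cdots>\ell_a\geq k+2$ and all $\ell_i\equiv k\pmod2$.
\item[(B)] Put $h:=\ell_1+\cdots+\ell_a$. On the normalized Jacquet module of $\Pi_p$ for the standard parabolic subgroup of type $(a,a)$, the element $\diag(p{\bf1}_a,p^{-1}{\bf1}_a)$ has an eigenvalue $\beta$ such that $p^h\beta$ is a $p$-adic unit.
\end{itemize}
By (A) a twist of $\Pi$ is cohomological, and $-\frac12,\frac12,\frac32$ are critical for $L(s,\Pi\times f)$ if $f$ has weight $k$. Condition (B) is ordinarity for a single maximal parabolic subgroup, known as the Panchishkin condition. Under these assumptions we show that
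$$
\frac{\#\{f\in\mathscr F_m\mid L(\frac12,\Pi\times f)=0\}}{\#\mathscr F_m}\;\ll\;\left(\frac{p+1}{2p}\right)^{m/2},
$$
where $\mathscr F_m$ is the set of all newforms of weight $k$ and of level dividing $Np^m$. The same holds for the exact level $Np^m$. If we fix a nebentypus outside a certain finite set, the family has about $p^m$ members, and the central value vanishes for only $O(p^{m/2})$ of them (Theorem \ref{thm:main} below). We have no result for odd $n$, nor for the finitely many excluded characters taken by themselves. In particular we do not treat self-dual families.

For twists by Dirichlet characters it is a known principle that $p$-adic interpolation carries non-vanishing from a non-central critical point to the center. It is used in higher rank by Dimitrov, Januszewski and Raghuram \cite{DJR} and by Januszewski \cite{Jan}. There are two obstacles to applying it to our family.

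The first is that no $p$-adic $L$-function is available. Many of our forms $f$ are supercuspidal at $p$, so such a function would have to live on a full deformation space. For $n=2$ it has been constructed by Loeffler and Hao \cite{Loe,HL}. We work instead with the Eisenstein cohomology of $\GL_{n+2}$, which sees ratios of successive critical values by the work of Harder and Raghuram \cite{HR}. Its $p$-adic variation was proposed by Harder \cite{Har}. The representations induced from $\pi_f^\vee|\cdot|^s\otimes\Pi$, for $s=\pm\frac12$, contribute up to twist to the cohomology of one boundary face, with two different coefficient systems. For $s=\frac12$ all these boundary classes extend to global classes. For $s=-\frac12$ none of them extends if $L(\frac12,\Pi\times f)=0$. On ordinary parts, both extension problems are governed by one module over the Iwasawa algebra of an open subgroup of $\GL_2(\ZZ_p)$. The first case shows that this module has rank zero, and the second then bounds the number of vanishing central values. Ranks of Iwasawa modules were used to count automorphic forms by Calegari and Emerton \cite{CE}. Their invariance under a change of coefficients is a $p$-adic counterpart of L\"uck's question on twisted $L^2$-Betti numbers \cite{Lueck}.

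The second obstacle is that the standard estimates for Iwasawa modules concern principal congruence subgroups, and their error terms are as large as the contribution of most forms on $\Gamma_1(Np^m)$. We therefore prove a bound that is uniform over all smooth representations (Theorem \ref{thm:general}), and we evaluate it by a method of Marshall \cite{Mar}.

As an application we obtain density one non-vanishing for $L(\frac12,\Sym^{2a-1}\Delta\times f)$ for every $a$, where $\Delta$ is Ramanujan's cusp form, and for unbalanced triple products.

\section*{Notation}

We fix an isomorphism $\Qpb\cong\CC$ and identify the two fields. Condition (B) refers to this choice. We write $\Ade$ and $\Ade_{\rm f}$ for the ad\`eles and the finite ad\`eles of $\QQ$, and $|\cdot|$ for the absolute value of the determinant. Parabolic induction and Jacquet modules are normalized unless we say otherwise, and $\sigma_R$ is the Jacquet module of $\sigma$ for a parabolic subgroup $R$. Standard parabolic subgroups are upper triangular. For a newform $f$ let $\pi_f$ be the associated unitary cuspidal representation, and put $L(s,\Pi\times f):=L(s,\Pi\times\pi_f)$. The gamma factor of this function is finite at $\frac12$, so it does not matter whether it is included.

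We put $e:=\frac{k-1}2$ and $d:=n+2$. By (A) the representation $\Pi|\cdot|^{e}$ is regular algebraic, so its Hecke eigenvalues lie in a number field \cite{Clo}. Let $\OO$ be the ring of integers of a finite extension of $\QQ_p$ containing them, and $\varpi$ a prime element of $\OO$. The symbol ${}^\vee$ denotes the contragredient of a representation, or the Pontryagin dual of a compact or discrete $\OO$-module.

Choose $c\geq2$ so large that the $\beta$-eigenspace in (B) has a non-zero vector fixed by $K'\times K'$, where $K'\subseteq\GL_a(\ZZ_p)$ is the principal congruence subgroup of level $p^c$. Let $K^1_r$ be the principal congruence subgroup of level $p^r$ in $\SL_2(\ZZ_p)$. Put
$$
K^1:=K^1_c,\qquad Z:=(1+p^c\ZZ_p)\cdot{\bf1}_2,\qquad K:=Z\times K^1\subseteq\GL_2(\ZZ_p).
$$
The groups $K$ and $K^1$ are uniform pro-$p$ groups, and $K$ contains the principal congruence subgroup of level $p^{c+1}$. The letter $V$ always denotes a smooth finite-dimensional representation of $K$ over $\Qpb$. Implied constants may depend on $\Pi,k,N,p$ and on the choices above.

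\section{Growth of Iwasawa modules}

The Iwasawa algebra $\Lambda:=\OO[[K]]$ is a local noetherian domain of finite global dimension. The rank of a finitely generated $\Lambda$-module is its dimension over the skew field of fractions. The results of this section adapt arguments of \cite{Harris,CE,Mar}. We give proofs, since we need them in a uniform shape.

\begin{definition}
A real-valued function $\delta(V)$ is {\em small} if there are $0\neq\alpha\in\Lambda$ and $C>0$ such that
$$
|\delta(V)|\leq C\cdot\dim\ker(\alpha\mid V)\qquad\text{for all }V.
$$
We write $\delta\approx\delta'$ if $\delta-\delta'$ is small.
\end{definition}

The dimension of the kernel of $\alpha\alpha'$ is at least that of $\alpha$ and that of $\alpha'$. Hence sums of small functions are small.

\begin{proposition}\label{prop:ext}
Let $M$ be a finitely generated $\Lambda$-module and $W$ a continuous finite-dimensional representation of $K$ over $\QQ_p$. Then
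$$
\dim\Hom_\Lambda(M,W\otimes V)\approx\rank M\cdot\dim W\cdot\dim V,
$$
and $\dim\Ext^i_\Lambda(M,W\otimes V)$ is small for every $i>0$.
\end{proposition}

\begin{proof}
Tensoring with a $K$-stable lattice in the dual of $W$, with the diagonal action, is exact and takes $\Lambda$ to a free module of rank $\dim W$. So we may assume that $W$ is trivial.

For $M=\Lambda/\Lambda\alpha$ with $\alpha\neq0$, the groups $\Ext^0$ and $\Ext^1$ are the kernel and the cokernel of $\alpha$ on $V$, and the others vanish. A torsion module $M$ is a quotient of a finite sum $M_0$ of such modules, and the kernel $M_1$ is again torsion. The exact sequences
$$
\Ext^{i-1}_\Lambda(M_1,V)\to\Ext^i_\Lambda(M,V)\to\Ext^i_\Lambda(M_0,V)
$$
show by induction on $i\geq0$ that $\dim\Ext^i_\Lambda(M,V)$ is small for every torsion module. A general $M$ contains a free submodule with torsion quotient, and the claim follows.
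\end{proof}

\begin{lemma}[{Harris \cite{Harris}}]\label{lem:harris}
Let $\Gamma$ be a uniform pro-$p$ group of dimension $g$, let $\mathbf F$ be a finite field of characteristic $p$, and let $0\neq\alpha\in\mathbf F[[\Gamma]]$. Then the kernel of $\alpha$ on $\mathbf F[\Gamma/\Gamma^{p^r}]$ has dimension $O_\alpha(p^{(g-1)r})$.
\end{lemma}

\begin{proof}
For the filtration by powers of the augmentation ideal, the graded ring of $\mathbf F[[\Gamma]]$ is $\mathbf F[x_1,\dots,x_g]$, and that of $\mathbf F[\Gamma/\Gamma^{p^r}]$ is its quotient by the $x_i^{p^r}$ \cite[Chapter 7]{DDMS}. So the dimension of the cokernel of $\alpha$ is at most the number of monomials with exponents less than $p^r$ that are not divisible by the leading monomial of the symbol of $\alpha$.
\end{proof}

Let $V_r$ be the regular representation of $K/K^{p^r}$, of dimension $p^{4r}$. Dividing $\alpha$ by a power of $\varpi$ and reducing modulo $\varpi$, we see that
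\begin{equation}\label{eq:regular}
\delta(V_r)=O(p^{3r})\qquad\text{for every small function }\delta.
\end{equation}

For integers $b,b'\geq j\geq c$ define the subgroup
$$
S(b,b',j):=\left\{\begin{pmatrix}x&y\\y'&x'\end{pmatrix}\in K^1\;\middle|\;y\in p^b\ZZ_p,\ y'\in p^{b'}\ZZ_p,\ x\in1+p^j\ZZ_p\right\},
$$
and put $S_r:=S(r,r,c)$ and $\eta:=\frac{p+1}{2p}<1$. The next lemma and its proof are a variant of \cite[Section 3]{Mar}.

\begin{lemma}\label{lem:marshall}
For $0\neq\alpha\in\mathbf F[[K^1]]$ the kernel of $\alpha$ on $\mathbf F[K^1/S_r]$ has dimension $O_\alpha(p^{2r}\eta^r)$.
\end{lemma}

\begin{proof}
Let $\mathscr N$ be the space of locally constant functions $K^1\to\mathbf F$ killed by $\alpha$, acting by left translation. Let $\nu(b,b',j)$ be the dimension of its invariants under right translation by $S(b,b',j)$. We have to bound $\nu(r,r,c)$. We claim that
\begin{equation}\label{eq:convex}
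2\nu(b,b',j)\leq\nu(b,b',j+1)+\nu(b-1,b',j)
\end{equation}
if $b'\in\{b-1,b\}$ and $b-j\geq c+2$. Put $\xi:=p^{b-j-1}/2$ and $u:=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)\in K^1$. For an element of $S:=S(b,b',j)$ we have
$$
u\begin{pmatrix}x&y\\y'&x'\end{pmatrix}u^{-1}\equiv\begin{pmatrix}x&\xi(1-x^2)/x\\y'&x'\end{pmatrix}\pmod{p^b},
$$
and $\xi(1-x^2)$ has valuation $b-1+v_p(1-x)-j$. Hence $u$ normalizes $S(b,b',j+1)$, and $uSu^{-1}$ is contained in $S(b-1,b',j)$ but not in $S$. As $S$ has index $p$ in $S(b-1,b',j)$, the groups $S$ and $uSu^{-1}$ generate the latter. Their spaces of invariants in $\mathscr N$ have equal dimensions, lie in the invariants of $S(b,b',j+1)$, and meet in the invariants of $S(b-1,b',j)$. This proves \eqref{eq:convex}. By transposition the same holds with the roles of $b$ and $b'$ exchanged.

Apply these inequalities $l:=r-2c-1$ times, starting from $(r,r,c)$ and always lowering the larger of $b,b'$. If $b+b'$ has been lowered $i$ times, the resulting group contains $K^1_{r-\lfloor i/2\rfloor}$, so by Lemma \ref{lem:harris} its invariants have dimension $O(p^{2r-i})$. Therefore
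$$
\nu(r,r,c)\ll2^{-l}\sum_{i=0}^l\binom li p^{2r-i}=p^{2r}\eta^l.\qedhere
$$
\end{proof}

\section{A control theorem for ordinary cohomology}\label{sec:control}

Let $G:=\GL_d$. We use its standard parabolic subgroups $P$, $Q$ and $R$ of types $(n,2)$, $(2,n)$ and $(a,2,a)$. The first two carry Eisenstein series, and the third defines ordinary parts. Let $L$ be the Levi subgroup of $R$, let $U$ be its unipotent radical and $U^-$ the opposite one. Put
$$
t:=\diag(p{\bf1}_a,{\bf1}_2,p^{-1}{\bf1}_a),\qquad L_0:=K'\times K\times K'\subseteq L(\ZZ_p).
$$
For $\mu>c$ we have the compact open subgroup
$$
J_\mu:=U^-(p^\mu\ZZ_p)\cdot L_0\cdot U(\ZZ_p),
$$
and we put $J:=J_{c+1}$ and $U_0^-:=U^-(p^{c+1}\ZZ_p)$. Then $J_\mu tJ_\mu=\bigsqcup_u utJ_\mu$, where $u$ runs through $U(\ZZ_p)/tU(\ZZ_p)t^{-1}$.

For $s\in\{\frac12,-\frac12\}$ let $\EE_s$ be the irreducible algebraic representation of $G$ whose highest weight $\lambda$ is given by
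\begin{equation}\label{eq:weight}
\lambda+\rho=\left(\tfrac{\ell_1}2-e,\dots,\tfrac{\ell_a}2-e,\;-s,\;1-k-s,\;-\tfrac{\ell_a}2-e,\dots,-\tfrac{\ell_1}2-e\right),
\end{equation}
where $\rho$ is half the sum of the positive roots. By (A) the right hand side is a strictly decreasing sequence in $\frac12+\ZZ$, as it has to be. Only its two middle entries depend on $s$. Hence, as a representation of $L$,
$$
\EE_s^{U^-}=W\otimes W_s,
$$
where $W$ is a representation of the two outer blocks that does {\em not} depend on $s$, and $W_s$ is a representation of the middle block of dimension $k-1$. On this subspace $t$ acts by $p^{-h'}$ with
$$
h':=\sum_{i=1}^a(\lambda_i-\lambda_{d+1-i})=h-a(a+2).
$$
On all other weight spaces it acts by higher powers of $p$.

Let $\sigma$ be an admissible representation of $G(\QQ_p)$. Given $V$, choose $\mu$ so large that $V$ is trivial on the principal congruence subgroup of level $p^\mu$. Then $J_\mu$ acts on $V$ through its middle block. On $(\sigma\otimes V)^{J_\mu}$ we have the operator
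$$
U_p:=p^{h'}\sum_u\sigma(ut)\otimes1.
$$
We write $\sigma[V]$ for the sum of its generalized eigenspaces whose eigenvalues are $p$-adic units. By \cite[Sections 3.3 and 4.1]{Cas} the projection $(\sigma\otimes V)^{J_\mu}\to(\sigma_R\otimes V)^{L_0}$ is surjective, $U_p$ is nilpotent on its kernel, and $\sum_u\sigma(ut)$ corresponds to $\delta_R(t)^{-1/2}t=p^{a(a+2)}t$. Thus
\begin{equation}\label{eq:jacquet}
\sigma[V]\cong\text{the part of }(\sigma_R\otimes V)^{L_0}\text{ on which }p^h\sigma_R(t)\text{ has unit eigenvalues}.
\end{equation}
In particular $\sigma[V]$ is independent of $\mu$ and exact in $\sigma$.

Let $N'\geq3$ be prime to $p$ and divisible by $N$ and by the prime-to-$p$ conductor of $\Pi$. Let $K^p$ be the principal congruence subgroup of level $N'$ in $\prod_{q\neq p}G(\ZZ_q)$, and let $K_\infty:=\RR_{>0}\SO(d)$. For $H\in\{G,Q\}$ put
$$
\XX_H:=H(\QQ)\backslash G(\Ade)/K_\infty K^p,
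$$
where $G(\Ade_{\rm f})$ has the discrete topology. Every compact open subgroup $K_p\subseteq G(\QQ_p)$ acts freely on $\XX_H$. The quotient $\XX_G/K_p$ is a locally symmetric space, and $\XX_Q/K_p$ is homotopy equivalent to its boundary face of type $Q$. Both have the homotopy type of a finite complex \cite{BS}. We obtain admissible representations
$$
\HH_H(s):=\varinjlim_{K_p}H^\bullet(\XX_H/K_p,\EE_s)
$$
of $G(\QQ_p)$ over $\Qpb$, where we sum over all degrees. As usual, the local system $\EE_s$ may be defined either by the action of $H(\QQ)$ or by that of $K_p$.

By a {\em correspondence} we mean a $G(\QQ_p)$-equivariant map between the singular chain complexes of the spaces $\XX_H$, with coefficients in $\OO$. The projection $\XX_Q\to\XX_G$ and the Hecke operators away from $p$ are examples.

The aim of this section is the following theorem. Its proof uses Hida's contraction argument \cite{Hida}, in the language of induced coefficient modules of Ash and Stevens \cite{AS}.

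\begin{theorem}[control theorem]\label{thm:control}
For $H\in\{G,Q\}$ there is a finitely generated $\Lambda$-module $M_H$, independent of $s$, together with linear maps
$$
\varepsilon_H:\HH_H(s)[V]\to\Hom_\Lambda(M_H,W_s\otimes V)
$$
for $s=\pm\frac12$ and all $V$, whose kernels and cokernels have small dimension. Correspondences act $\Lambda$-linearly on the $M_H$, compatibly with the maps $\varepsilon_H$.
\end{theorem}

We need some preparation. For a $J$-module $B$ let $C^\bullet(B)$ be the complex of $J$-equivariant singular cochains on $\XX_H$ with values in $B$. It is exact in $B$. Its cohomology $H^\bullet(B)$ is that of $\XX_H/J$, so it commutes with direct limits and is finite for finite $B$. If the action on $B$ extends to the semigroup $\Sigma:=\bigcup_{i\geq0}Jt^iJ$, then $JtJ$ defines an endomorphism $U_p$ of $C^\bullet(B)$ which is natural in $B$. Its $i$-th power is the operator of $Jt^iJ$. If moreover $B$ is a union of finite $\OO[\Sigma]$-modules, the idempotent $\lim U_p^{i!}$ is defined on $H^\bullet(B)$, and we call its image $H^\bullet_{\rm ord}(B)$.

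Let $A$ be a torsion $\OO$-module with a smooth action of $L_0$. Extend this action to $R^0:=t^\ZZ L_0U(\QQ_p)$ by letting $t$ and $U(\QQ_p)$ act trivially. The set $JR^0=U_0^-R^0$ is stable under left multiplication by $\Sigma^{-1}$, because $t^{-1}U_0^-t\subseteq U_0^-$. Hence $\Sigma$ acts by left translation on
$$
\II(A):=\{\phi:JR^0\to A\text{ locally constant}\mid\phi(yr)=r^{-1}\phi(y)\text{ for }r\in R^0\}.
$$
Restriction identifies $\II(A)$ with the locally constant functions $U_0^-\to A$, and then $(t\phi)(y)=\phi(t^{-1}yt)$. So $\II$ is an exact functor and $\II(A)$ is a union of finite $\OO[\Sigma]$-modules. If $L_0$ acts on $A$ through its reduction modulo $p^\mu$, the functions on $U_0^-/U^-(p^\mu\ZZ_p)$ form a $\Sigma$-submodule $\II_\mu(A)=\Ind_{J_\mu}^JA$.

Let $\EE_s^\circ$ be the Weyl lattice over $\ZZ_p$ generated by a lowest weight vector. We let $\Sigma$ act on it with $t$ acting as $p^{h'}t$. Its $U^-$-invariants are a tensor product $W^\circ\otimes W_s^\circ$ of Weyl lattices, with $W^\circ$ independent of $s$. The powers of $p^{h'}t$ converge to a projection ${\rm pr}:\EE_s^\circ\to W^\circ\otimes W_s^\circ$, which is $L(\ZZ_p)$-equivariant and $U(\ZZ_p)$-invariant.

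\begin{lemma}\label{lem:contraction}
Suppose that $L_0$ acts on $A$ through its reduction modulo $p^\mu$. The map
$$
\Phi:\EE_s^\circ\otimes\II_\mu(A)\to\II(W^\circ\otimes W_s^\circ\otimes A),\qquad
\Phi(v\otimes\phi)(y)={\rm pr}(y^{-1}v)\otimes\phi(y)\quad(y\in J),
$$
is $\Sigma$-equivariant and induces an isomorphism on $H^\bullet_{\rm ord}$.
\end{lemma}

\begin{proof}
Equivariance for $J$ is clear. For $t$ it follows from
$$
{\rm pr}(y^{-1}p^{h'}tv)={\rm pr}((t^{-1}yt)^{-1}v),\qquad y\in U_0^-.
$$
Every function in the target becomes constant on $U_0^-$ after applying a power of $t$. Constant functions lie in the image of $\Phi$, since $W^\circ\otimes W_s^\circ$ is fixed by $U_0^-$. Next let $x=\sum_jv_j\otimes\phi_j$ lie in the source. As $A$ is torsion, $t^ix$ is for large $i$ the constant function with value $\sum_j{\rm pr}(v_j)\otimes\phi_j(1)=\Phi(x)(1)$. This vanishes if $\Phi(x)=0$.

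So every finite $\Sigma$-submodule of the kernel or of the cokernel of $\Phi$ is killed by $Jt^iJ$ for some $i$. Hence both have trivial ordinary cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}]
For a torsion $\OO$-module $A$ with smooth $K$-action put
$$
F^j(A):=H^j_{\rm ord}(\II(W^\circ\otimes A)),\qquad M^j:=F^j(\Lambda^\vee)^\vee.
$$
These do not involve $s$. Right multiplication on $\Lambda$ makes $M^j$ a compact right $\Lambda$-module, and $F^j(X^\vee)^\vee=M^j\otimes_\Lambda X$ for finitely generated free modules $X$. Suppose that $A^\vee$ is finitely generated, and choose a finite free resolution $X_\bullet\to A^\vee$. The double complex $C^\bullet(\II(W^\circ\otimes X_\bullet^\vee))$ has a $U_p$-equivariant spectral sequence. Taking ordinary parts and dualizing, we get
\begin{equation}\label{eq:ss}
E^2_{ij}=\Tor_i^\Lambda(M^j,A^\vee)\;\Longrightarrow\;F^{i+j}(A)^\vee.
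\end{equation}

For $A=\OO/\varpi$ the abutment is finite. If $M^{j'}$ is finitely generated for all $j'<j$, then the terms $E^2_{ij'}$ with $j'<j$ are finite, and hence so is $E^2_{0j}$. By the topological Nakayama lemma and induction, all $M^j$ are finitely generated. They vanish for large $j$. Let $M_H$ be their sum, made into a left module by inversion on $K$.

Now let $V^\circ$ be a $K$-stable lattice in a model of $V$ over a finite extension of $\OO[1/p]$, and take $A=W_s^\circ\otimes V^\circ\otimes\QQ_p/\ZZ_p$. By Lemma \ref{lem:contraction} and Shapiro's lemma,
$$
F^j(A)=H^j_{\rm ord}(\XX_H/J_\mu,\EE_s^\circ\otimes V^\circ\otimes\QQ_p/\ZZ_p).
$$
Here Shapiro's isomorphism respects $U_p$, because it is given by evaluation at $1$ and the same representatives $ut$ serve for $J$ and $J_\mu$. Invert $p$ in \eqref{eq:ss}, take linear duals and extend scalars to $\Qpb$. We obtain a spectral sequence with terms $\Ext^i_\Lambda(M^j,W_s\otimes V)$ and abutment $\HH_H(s)[V]$. Let $\varepsilon_H$ be its edge map. The dimensions of its kernel and cokernel are bounded by the total dimension of the terms with $i>0$. This is small by Proposition \ref{prop:ext}, since only finitely many pairs $(i,j)$ occur. The whole construction is natural for correspondences.
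\end{proof}

\section{Eisenstein classes and central values}

In this section $\pi$ runs through the cuspidal representations of $\GL_2(\Ade)$ with $\pi_\infty=D_{k-1}$. For $s=\pm\frac12$ put
$$
\tau_s(\pi):=\Ind_{Q(\Ade)}^{G(\Ade)}\left(\pi|\cdot|^{e+s}\otimes\Pi|\cdot|^e\right).
$$
By \eqref{eq:weight} it has the infinitesimal character of $\EE_s^\vee$.

We recall the cohomology of the boundary face, following Harder and Schwermer (see \cite{Sch} and \cite[Chapter 4]{HR}). Let $Y_i:=\GL_i(\QQ)\backslash\GL_i(\Ade)/\RR_{>0}\SO(i)$. Then $\HH_Q(s)$ is the space of $K^p$-invariants in
\begin{equation}\label{eq:face}
\bigoplus_w{}^{\rm u}\!\Ind_{Q(\Ade_{\rm f})}^{G(\Ade_{\rm f})}\left(H^\bullet(Y_2,\EE_w')\otimes H^\bullet(Y_n,\EE_w'')\right)^+.
\end{equation}
Here the induction is unnormalized, and $+$ denotes the invariants under the simultaneous action of the non-trivial components of ${\rm O}(2)$ and ${\rm O}(n)$. The $\EE_w'\otimes\EE_w''$ are the irreducible constituents of the Lie algebra cohomology of the unipotent radical of $Q$ with values in $\EE_s$. By Kostant's theorem they correspond bijectively to the ways of distributing the entries of \eqref{eq:weight} among the two blocks.

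For a prime $q\nmid pN'$ we have $G(\QQ_q)/G(\ZZ_q)=Q(\QQ_q)/Q(\ZZ_q)$. Hence the double cosets of $Q(\ZZ_q)$ in $Q(\QQ_q)$ define correspondences on $\XX_Q$. Let $T_{q,i}$ be the one given by $\diag({\bf1}_2,q{\bf1}_i,{\bf1}_{n-i})$, for $1\leq i\leq n$. This double coset has the same coset representatives as the corresponding double coset in the Levi subgroup. So the $T_{q,i}$ commute, and they act on \eqref{eq:face} through the standard Hecke operators of $Y_n$. Let $\ida\subseteq\OO[T_{q,i}]$ be the kernel of the system of eigenvalues of $\Pi|\cdot|^{e-1}$, where the shift by $-1$ comes from the modulus character of $Q$. Let $I(s)\subseteq\HH_Q(s)$ be the generalized eigenspace of this system.

\begin{proposition}\label{prop:face}
The space $I(s)$ is killed by $\ida$, and as a representation of $G(\QQ_p)$ it decomposes as
$$
I(s)=I_{\rm Eis}(s)\oplus\bigoplus_\pi I_\pi(s)
$$
with the following properties.
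\begin{itemize}
\item[(i)] $I_\pi(s)$ consists of the classes of $(\lieg,K_\infty)$-cocycles with values in $\tau_s(\pi)^{K^p}\otimes\EE_s$. It is a direct sum of copies of $\tau_s(\pi)_p$, and it is non-zero if the conductor of $\pi$ divides $Np^\infty$.
\item[(ii)] $\dim I_{\rm Eis}(s)[V_r]=O(p^{3r})$.
\end{itemize}
\end{proposition}

\begin{proof}
By \cite{Fra,FS} and strong multiplicity one for isobaric representations \cite{JS}, the generalized eigenspace in $H^\bullet(Y_n,\EE_w'')$ is the contribution of $\Pi|\cdot|^{e-1}$ to cuspidal cohomology. In particular it is an eigenspace. It is non-zero exactly when the infinitesimal characters match \cite{Clo}, and this happens only for the $w$ which assigns the two middle entries of \eqref{eq:weight} to $\GL_2$.

For this $w$, the cuspidal part of $H^\bullet(Y_2,\EE_w')$ contains the finite part of each $\pi|\cdot|^{e+s+a}$ twice, once with each sign at infinity, by the Eichler-Shimura isomorphism. This gives the summands $I_\pi(s)$ and their description by cocycles \cite{Sch}. Both signs occur, so passing to the $+$-part loses no $\pi$. If the conductor of $\pi$ divides $Np^\infty$, then $\pi$ and $\Pi$ have vectors of principal level $N'$ away from $p$, and hence so does $\tau_s(\pi)$. This proves (i).

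The non-cuspidal part of $H^\bullet(Y_2,\EE_w')$ gives $I_{\rm Eis}(s)$. It is built from subquotients of principal series attached to pairs $(\chi_1,\chi_2)$ of Dirichlet characters times fixed powers of $|\cdot|$, each pair with bounded multiplicity. Only pairs with conductors dividing $N'p^{r+c+1}$ contribute to $I_{\rm Eis}(s)[V_r]$, and there are $O(p^{2r})$ of these. For each pair the $K^p$-invariants away from $p$ have bounded dimension, and the Jacquet module for $R$ at $p$ has bounded length. An irreducible representation of $L(\QQ_p)$ has $O(p^r)$ independent vectors fixed by $K'\times K^{p^r}\times K'$. Indeed, the outer blocks contribute a bounded factor by uniform admissibility \cite{Ber}, and an irreducible representation of $\GL_2(\QQ_p)$ has at most $(p+1)p^{i-1}$ independent vectors of principal level $p^i$. Now (ii) follows from \eqref{eq:jacquet}.
\end{proof}

We define a map
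$$
\Res:\HH_G(s)\to\HH_Q(s).
$$
For $n>2$ it is the pullback along $\XX_Q\to\XX_G$. For $n=2$ we have $P=Q$ and need a small modification. Fix a prime $q_0\nmid pN'$, and let $T_0$ be the correspondence on $\XX_Q$ given by $\diag(q_0^{-1}{\bf1}_2,{\bf1}_2)$. On the spherical vectors of all representations $\Ind_Q^G(\Pi|\cdot|^e\otimes\,\ast\,)$ it acts by one scalar $\theta_0\in\OO$. On $I_\pi(s)$ it acts by a scalar of complex absolute value $q_0^{2s}|\theta_0|\neq|\theta_0|$. We let $\Res$ be the pullback followed by $T_0-\theta_0$. In both cases $\Res$ comes from a correspondence that does not depend on $s$.

Let $\mathscr Z$ be the set of those $\pi$ of conductor dividing $Np^\infty$ for which
$$
L(\half,\Pi\times\pi^\vee)=0.
$$
The next theorem is a form of the description of rank one Eisenstein cohomology in \cite[Chapter 6]{HR}. We need it in all degrees at once, so we derive it from Franke's theorem.

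\begin{theorem}\label{thm:eisenstein}
\begin{itemize}
\item[(i)] For $s=\frac12$ the image of $\Res$ contains every $I_\pi(s)$.
\item[(ii)] For $s=-\frac12$ the image of $\Res$ meets $\bigoplus_{\pi\in\mathscr Z}I_\pi(s)$ only in $0$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $(\sigma_1,\sigma_2)$ be $(\pi,\Pi)$ or $(\Pi,\pi)$. Let $\varphi_z$ be a standard section of the representation induced from $\sigma_1|\cdot|^{z_1}\otimes\sigma_2|\cdot|^{z_2}$, where $z=z_1-z_2$ varies and the central character stays fixed. The constant terms of the Eisenstein series $E(\varphi_z)$ are $\varphi_z$ along the inducing parabolic subgroup and $M(z)\varphi_z$ along its associate. For $n=2$ these subgroups coincide and the two terms are added. The poles of $E(\varphi_z)$ are those of $M(z)\varphi_z$ \cite{MW95}. In terms of completed $L$-functions,
$$
M(z)=\frac{L(z,\sigma_1\times\sigma_2^\vee)}{\epsilon(z,\sigma_1\times\sigma_2^\vee)L(z+1,\sigma_1\times\sigma_2^\vee)}\cdot M^{\rm norm}(z),
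$$
where the normalized operator is holomorphic for ${\rm Re}(z)\geq0$, because the local components are unitary and generic \cite[Proposition I.10]{MW89}. The numerator is entire, as $\Pi$ is not a twist of $\pi$ \cite[Appendice]{MW89}. The denominator does not vanish at $z=\frac12$ \cite{JS}. So $E(\varphi_z)$ and $M(z)$ are holomorphic at $z=\frac12$. Moreover
\begin{equation}\label{eq:Mzero}
M(\half)=0\qquad\text{if }(\sigma_1,\sigma_2)=(\Pi,\pi)\text{ and }\pi\in\mathscr Z.
\end{equation}
Recall also that if a class on $\XX_G$ is represented by a cocycle with values in automorphic forms, then its pullback to $\XX_Q$ is represented by the constant term along $Q$ \cite{Sch}.

For (i) take $(\sigma_1,\sigma_2)=(\pi,\Pi)$ and a cocycle $\omega$ with values in $\tau_{1/2}(\pi)^{K^p}\otimes\EE_{1/2}$. Then $E(\omega)$ is a cocycle. Its constant term along $Q$ is $\omega$ if $n>2$. If $n=2$ it is $\omega+M(\frac12)\omega$, and $T_0-\theta_0$ kills the second term and multiplies the first by a non-zero scalar. This proves (i).

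For (ii) we use the spherical Hecke algebra of $G$ away from $pN'$ (and $q_0$), which commutes with $\Res$. It suffices to show for each $\pi\in\mathscr Z$ that $\Res$ kills the generalized eigenspace in $\HH_G(-\frac12)$ for the eigenvalues of $\tau_{-1/2}(\pi)$. By \cite[Theorem 18]{Fra}, cohomology is computed by automorphic forms. By the decomposition according to cuspidal support \cite[Theorem 1.4]{FS} and by \cite{JS}, our generalized eigenspace is
$$
H^\bullet(\lieg,K_\infty;\mathscr A\otimes\EE_{-1/2})^{K^p},
$$
where $\mathscr A$ is spanned by the derivatives $\partial_z^jE(\varphi_z)|_{z=1/2}$, $j\geq0$, for $(\sigma_1,\sigma_2)=(\Pi,\pi)$. We show that the derivatives of positive order are not needed.

Write $\varphi_z=\varphi_{1/2}\cdot\exp((z-\frac12)x)$, where $x$ is the logarithm of a positive character of $P(\Ade)$, extended by the Iwasawa decomposition. The part of the constant term along $P$ with exponent $z=\frac12$ sends $\partial_z^jE(\varphi_z)|_{z=1/2}$ to $\varphi_{1/2}x^j$. It is therefore an isomorphism
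$$
\mathscr A\cong\Ind_{P(\Ade)}^{G(\Ade)}\left(\Pi|\cdot|^e\otimes\pi|\cdot|^{e-1/2}\otimes\CC[x]\right).
$$
Under it $D:=d/dx$ becomes a surjective and locally nilpotent endomorphism of $\mathscr A$, whose kernel $\mathscr A_0$ consists of the values $E(\varphi_{1/2})$. The Casimir operator acts on $\varphi_z$ by $\gamma_0+\gamma z^2$, with constants $\gamma_0$ and $\gamma\neq0$. So it acts on $\mathscr A$ by $\gamma_0+\gamma(\frac12+D)^2$. By Wigner's lemma \cite[Chapter I]{BW} it acts on the cohomology by its eigenvalue on $\EE_{-1/2}^\vee$, which is $\gamma_0+\gamma/4$. Hence $D(1+D)$ is zero on cohomology. Since $1+D$ is invertible, so is $D$. The long exact sequence of
$$
0\to\mathscr A_0\to\mathscr A\xrightarrow{D}\mathscr A\to0
$$
now shows that every class is represented by $E(\omega)$, for a cocycle $\omega$ with values in the induced representation at $z=\frac12$.

By \eqref{eq:Mzero} the constant term of $E(\omega)$ along $Q$ vanishes if $n>2$. If $n=2$ it equals $\omega$, which is killed by $T_0-\theta_0$. This proves (ii).
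\end{proof}

\section{A general bound for the vanishing locus}

We now compare the two coefficient systems.

\begin{theorem}\label{thm:general}
Assume {\rm(A)} and {\rm(B)}. There are $0\neq\alpha\in\Lambda$ and $C>0$ such that
$$
\sum_{\pi\in\mathscr Z}\dim(\pi_p\otimes V)^K\leq C\cdot\dim\ker(\alpha\mid V)
$$
for every smooth finite-dimensional representation $V$ of $K$.
\end{theorem}

\begin{proof}
Let $B(s)\subseteq\HH_Q(s)$ be the image of $\Res$, and put
$$
\delta_s(V):=\dim\frac{I(s)[V]+B(s)[V]}{B(s)[V]}.
$$
This counts the ordinary classes in $I(s)$ that do not come from $\XX_G$. We first show that $\delta_{1/2}\approx\delta_{-1/2}$.

Let $M'$ and $M''$ be the kernel and the cokernel of the map $M_Q\to M_G$ induced by $\Res$. In $\Hom_\Lambda(M_Q,W_s\otimes V)$ consider the subspaces
$$
\tilde I:=\Hom_\Lambda(M_Q/\ida M_Q,W_s\otimes V),\qquad\tilde B:=\Hom_\Lambda(M_Q/M',W_s\otimes V).
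$$
The map $\varepsilon_Q$ commutes with the $T_{q,i}$ and has a cokernel of small dimension. So it maps $I(s)[V]$ onto a subspace of small codimension in the generalized eigenspace for $\ida$ of its target. This subspace lies in $\tilde I$, because $\ida$ kills $I(s)$, and $\tilde I$ lies in that generalized eigenspace. Hence $\varepsilon_Q(I(s)[V])$ has small codimension in $\tilde I$.

The image of $\Hom_\Lambda(M_G,W_s\otimes V)$ lies in $\tilde B$. Its codimension there is at most $\dim\Ext^1_\Lambda(M'',W_s\otimes V)$, which is small. By exactness $B(s)[V]$ is the image of $\HH_G(s)[V]$. Since $\varepsilon_G$ has a cokernel of small dimension, $\varepsilon_Q(B(s)[V])$ has small codimension in $\tilde B$.

The kernel of $\varepsilon_Q$ has small dimension as well. With Proposition \ref{prop:ext} we conclude that
\begin{equation}\label{eq:defect}
\delta_s(V)\approx\dim\tilde I-\dim(\tilde I\cap\tilde B)\approx r_0\cdot(k-1)\cdot\dim V,
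\end{equation}
where
$$
r_0:=\rank(M_Q/\ida M_Q)-\rank(M_Q/(\ida M_Q+M'))
$$
does not depend on $s$.

Take $s=\frac12$ and $V=V_r$. By Theorem \ref{thm:eisenstein} (i) and Proposition \ref{prop:face} (ii),
$$
\delta_{1/2}(V_r)\leq\dim I_{\rm Eis}(\half)[V_r]=O(p^{3r}).
$$
Since $\dim V_r=p^{4r}$, equations \eqref{eq:regular} and \eqref{eq:defect} force $r_0=0$. Therefore $\delta_{-1/2}$ is small. On the other hand Theorem \ref{thm:eisenstein} (ii) and Proposition \ref{prop:face} (i) give
$$
\delta_{-1/2}(V)\geq\sum_{\pi\in\mathscr Z}\dim\tau_{-1/2}(\pi)_p[V].
$$

It remains to bound each term from below, and this is where (B) enters. By the geometric lemma \cite[2.12]{BZ}, the Jacquet module of $\tau_{-1/2}(\pi)_p$ for $R$ has a subquotient on which the middle block acts through $\pi_p|\cdot|^{e-1/2}$, and the outer blocks act through the Jacquet module of type $(a,a)$ of $\Pi_p|\cdot|^e$. The twists are trivial on $t$ and on $L_0$. By (B), the choice of $c$ and \eqref{eq:jacquet} we get
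$$
\dim\tau_{-1/2}(\pi)_p[V]\geq\dim(\pi_p\otimes V)^K,
$$
which completes the proof.
\end{proof}

\section{Non-vanishing for almost all newforms}

Let $\mathscr F_m$ be the set of normalized newforms of weight $k$ whose level divides $Np^m$. In this section $\psi$ denotes a primitive Dirichlet character of conductor dividing $Np^\infty$ with $\psi(-1)=(-1)^k$, and $\mathscr F_m(\psi)\subseteq\mathscr F_m$ is the subset of forms with nebentypus $\psi$. The classical dimension formulas give, for large $m$,
$$
\#\mathscr F_m\asymp p^{2m},\qquad\#\mathscr F_m(\psi)\asymp_\psi p^m.
$$
The forms of exact level $Np^m$ make up a positive proportion of $\mathscr F_m$ \cite{Martin}. Let $\mathscr F_m^0\subseteq\mathscr F_m$ and $\mathscr F_m^0(\psi)\subseteq\mathscr F_m(\psi)$ be the subsets defined by $L(\frac12,\Pi\times f)=0$. Recall that $\eta=\frac{p+1}{2p}$.

\begin{theorem}\label{thm:main}
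Let $n$ be even, and let $\Pi$ be a unitary cuspidal representation of $\GL_n(\Ade)$ satisfying {\rm(A)} and {\rm(B)}. Then
\begin{equation}\label{eq:main}
\#\mathscr F_m^0\ll p^{2m}\eta^{m/2}.
\end{equation}
In particular the proportion of newforms $f$ of weight $k$ on $\Gamma_1(Np^m)$ with $L(\frac12,\Pi\times f)\neq0$ tends to $1$ as $m\to\infty$. Furthermore there is a finite set $\Psi$ of characters such that for every $\psi\notin\Psi$
\begin{equation}\label{eq:fixed}
\#\mathscr F_m^0(\psi)\ll_\psi p^{m/2}.
\end{equation}
\end{theorem}

\begin{proof}
The map $f\mapsto\pi:=\pi_f^\vee$ embeds $\mathscr F_m^0(\psi)$ into $\mathscr Z$. Let $\omega$ be the restriction to $\ZZ_p^\times$ of the central character of $\pi_p$. It depends only on $\psi$. Fix a topological generator $z_0$ of $Z$ and put $\zeta:=\omega(z_0)^{-1}$. This is a root of unity of $p$-power order, and each value of $\zeta$ arises from only finitely many $\psi$.

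Let $\alpha$ be as in Theorem \ref{thm:general}. We may assume that it is not divisible by $\varpi$. Write $\alpha=\sum_{i\geq0}\alpha_i(z_0-1)^i$ with $\alpha_i\in\OO[[K^1]]$, and let $i_0$ be minimal with $\alpha_{i_0}\not\equiv0\pmod\varpi$. If $Z$ acts on $V$ through $\omega^{-1}$, then $\alpha$ acts on $V$ as
$$
\alpha(\zeta):=\sum_{i\geq0}\alpha_i(\zeta-1)^i.
$$
When the order of $\zeta$ is large, $(\zeta-1)^{-i_0}\alpha(\zeta)$ is integral and has the same reduction as $\alpha_{i_0}$. So the set $\Psi$ of those $\psi$ for which $\alpha(\zeta)=0$ is finite. For $\psi\notin\Psi$, a scalar multiple of $\alpha(\zeta)$ is integral with non-zero reduction $\bar\alpha_\psi\in\mathbf F[[K^1]]$, where $\mathbf F$ is a finite field. We can arrange that only finitely many different elements $\bar\alpha_\psi$ occur.

Let $m\geq2c$ and $r:=\lceil m/2\rceil$. For $f\in\mathscr F_m^0(\psi)$ let $v$ be the new vector of $\pi_p$, and put
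$$
v':=\pi_p(\diag(p^r,1))v.
$$
A matrix in $\GL_2(\ZZ_p)$ whose off-diagonal entries are divisible by $p^r$ acts on $v'$ through the value of $\omega$ at its lower right entry. So $Z\times S_r$ acts on $v'$ by a character $\theta$ that depends only on $\psi$. Take
$$
V:=\Ind_{Z\times S_r}^K\theta^{-1}.
$$
Then $(\pi_p\otimes V)^K\neq0$ by Frobenius reciprocity. As $\theta$ has $p$-power order, the standard lattice in $V$ reduces to $\mathbf F[K^1/S_r]$. Theorem \ref{thm:general} and Lemma \ref{lem:marshall} give
$$
\#\mathscr F_m^0(\psi)\leq C\cdot\dim\ker(\bar\alpha_\psi\mid\mathbf F[K^1/S_r])\ll p^m\eta^{m/2},
$$
uniformly in $\psi\notin\Psi$. There are $O(p^m)$ characters of conductor dividing $Np^m$, and those in $\Psi$ account for $O(p^m)$ forms in all. This proves \eqref{eq:main}.

Now fix $\psi\notin\Psi$, and let $m$ be so large that $\omega$ is trivial on $1+p^r\ZZ_p$. Then $v'$ and all its translates under $\GL_2(\ZZ_p)$ are fixed by $K^1_r$. Consider the Kirillov model of $\pi_p$ for an additive character $\chi$ of conductor $\ZZ_p$. There $v$ is a non-zero constant on $\ZZ_p^\times$, so $v'$ is a non-zero constant on $p^{-r}\ZZ_p^\times$. The matrix $\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ multiplies $v'$ by $x\mapsto\chi(xy)$. For $y\in\ZZ_p$ these characters span all functions on $p^{-r}\ZZ_p^\times/\ZZ_p$. Hence
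$$
\dim\pi_p^{K^1_r}\geq(p-1)p^{r-1}.
$$
Let $V$ be the regular representation of $K^1/K^1_r$, with $Z$ acting through $\omega^{-1}$. Then $(\pi_p\otimes V)^K\cong\pi_p^{K^1_r}$, and Theorem \ref{thm:general} and Lemma \ref{lem:harris} give
$$
(p-1)p^{r-1}\cdot\#\mathscr F_m^0(\psi)\ll p^{2r}.
$$
This proves \eqref{eq:fixed}.
\end{proof}

\begin{remark}
One should not expect $\Psi$ to be empty in general. If $\Pi^\vee\cong\Pi\otimes\psi$, then $L(s,\Pi\times f)$ is self-dual for $f\in\mathscr F_m(\psi)$, and its root number may be $-1$. Our proof determines neither $\Psi$ nor the implied constants.
\end{remark}

A finite union of sets of density zero has density zero. So, in contrast to a positive proportion, our result can be applied to several representations at once.

\begin{corollary}\label{cor:simultaneous}
Let $\Pi_1,\dots,\Pi_j$ be unitary cuspidal representations of general linear groups of even ranks which satisfy {\rm(A)} and {\rm(B)} for the same $k$ and $p$. Then
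$$
L(\half,\Pi_1\times f)\cdots L(\half,\Pi_j\times f)\neq0
$$
for all $f\in\mathscr F_m$ outside a subset of proportion $O(\eta^{m/2})$.
\end{corollary}

\section{Symmetric powers and triple products}

Suppose that $\Pi$ satisfies (A) and is unramified at $p$, with Satake parameters $x_1,\dots,x_n$. Their product is a root of unity, and the eigenvalues in (B) are the quotients $x_1\cdots x_a/(x_{a+1}\cdots x_n)$ for the various orderings. So (B) holds if and only if $p^{h/2}x_1\cdots x_a$ is a $p$-adic unit for some ordering.

Let $g$ be a newform of weight $\kappa$ without complex multiplication. Assume that its level is prime to $p$ and that its $p$-th coefficient is a $p$-adic unit. Then the Satake parameters of $\pi_g$ at $p$ have valuations $\pm\frac{\kappa-1}2$. By Newton and Thorne \cite{NT}, $\Sym^{2a-1}\pi_g$ is a cuspidal representation of $\GL_{2a}(\Ade)$. It has
$$
\ell_i=(2a+1-2i)(\kappa-1),
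$$
and its Satake parameters at $p$ have valuations $\pm\ell_i/2$. Hence (B) holds, and Corollary \ref{cor:simultaneous} gives the following.

\begin{corollary}
Let $2\leq k\leq\kappa-3$ and $k\not\equiv\kappa\pmod2$. For every $a\geq1$ we have
$$
\prod_{i=1}^aL(\half,\Sym^{2i-1}g\times f)\neq0
$$
for all $f\in\mathscr F_m$ outside a subset of proportion $O(\eta^{m/2})$.
\end{corollary}

For example, Ramanujan's form $\Delta$ is ordinary at $11$, as $\tau(11)=534612\equiv1\pmod{11}$. Let $k\in\{3,5,7,9\}$ and $a\geq1$. Among the newforms $f$ of weight $k$ on $\Gamma_1(11^m)$, the proportion with $L(\frac12,\Sym^{2a-1}\Delta\times f)=0$ is then $O((6/11)^{m/2})$. These $L$-functions have degree $4a$.

Finally let $g'$ be a second newform without complex multiplication, of level prime to $p$ and of weight $\kappa'$ with $2\leq\kappa'<\kappa$. It need not be ordinary. By Ramakrishnan \cite{Ram}, $\pi_g\boxtimes\pi_{g'}$ is a cuspidal representation of $\GL_4(\Ade)$. It has $(\ell_1,\ell_2)=(\kappa+\kappa'-2,\kappa-\kappa')$, so $h=2\kappa-2$. Let $x$ be the Satake parameter of $\pi_g$ of valuation $-\frac{\kappa-1}2$, and let $y,y'$ be those of $\pi_{g'}$. Then $xy\cdot xy'$ has valuation $-h/2$, so (B) holds.

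\begin{corollary}
If $\kappa\geq\kappa'+k+2$ and $\kappa+\kappa'+k$ is even, then the bounds \eqref{eq:main} and \eqref{eq:fixed} hold for the number of newforms $f$ with $L(\frac12,g\times g'\times f)=0$.
\end{corollary}

\end{document}
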